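\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\U}{{\rm U}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\DD}{\mathcal D}
\newcommand{\pp}{\mathfrak p}

\numberwithin{equation}{section}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{cor}{Corollary}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}

\title{Algebraic cycles on ball quotients and poles of $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\addcontentsline{toc}{section}{Introduction}
\section*{Introduction}

Let $F\neq\Q$ be a totally real field and $E$ a totally imaginary quadratic extension of $F$. Let $V$ be a hermitian space over $E$ of dimension $N=n+1\geq 3$, of signature $(n,1)$ at one real place $v_1$ and positive definite at the others. Put $G=\U(V)$. To each neat compact open subgroup $K$ of $G(\A_{F,f})$ is attached a Shimura variety $X=X_K$. It is smooth and projective of dimension $n$ over $E$, and its complex components are quotients of the unit ball in $\C^n$.

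For a finite extension $M$ of $E$, Tate's conjectures predict that three numbers coincide:
\begin{itemize}
\item the dimension of the space $\ZZ^p(X_M)$ of classes of $M$-rational cycles of codimension $p$;
\item the dimension of the space of $\ell$-adic Tate classes over $M$ in $H^{2p}$;
\item the order of the pole at $s=p+1$ of the $L$-function of $H^{2p}$ over $M$.
\end{itemize}
Ramakrishnan [Ra] studied these numbers in the middle dimension of Hilbert modular fourfolds, for cusp forms without complex multiplication. His work extends that of Harder, Langlands and Rapoport on surfaces [HLR], and he stressed how little is known beyond divisors. For ball quotients, Blasius and Rogawski [BlRo] treated the case $n=2$. Bergeron, Millson and Moeglin [BMM] proved that Hodge and Tate classes are algebraic when $p$ lies outside the open interval $(n/3,2n/3)$. This leaves out the middle degree, and with it all of the tempered cohomology, which is the counterpart of the cuspidal cohomology studied in [HLR] and [Ra]. We treat that part here, in every dimension and including the CM case.

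The Hecke operators decompose the cohomology of $X$ into pieces $H^*[\psi]$, indexed by parameters
\[
\psi=\Pi_1[k_1]\boxplus\dots\boxplus\Pi_s[k_s].
\]
Here $\Pi_j$ is a unitary cuspidal representation of $\GL(m_j,\A_E)$, the integer $k_j\geq1$ is the \emph{length} of the summand, and $\sum m_jk_j=N$ (see section 2). We say that $\psi$ is \emph{tempered} if all the lengths are $1$. A \emph{Tate summand} is a summand $\chi[k]$ with $\chi$ a character of finite order; there is at most one. We call $\psi$ \emph{exceptional} if it has a Tate summand $\chi[k]$ and another summand $\Pi[k']$ such that
\[
k'\geq k+2,\qquad\text{or}\qquad k'=k+1\ \text{ and }\ L(\tfrac12,\Pi\otimes\chi^{-1})=0 .
\]
A tempered parameter is never exceptional.

Write $\DD^p(X)$ for the span of the push-forwards to $X$ of intersections of $p$ divisors on the covers $X_{K'}$, over $\overline\Q$. Say that $M$ is \emph{solvable} over $E$ if it is reached from $E$ by a tower of cyclic extensions. Below, $S$ is a sufficiently large finite set of places.

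\begin{thmA}
Let $\psi$ be a parameter which is not exceptional, for instance a tempered one, and let $0\leq p\leq n$.
\begin{enumerate}
\item[(i)] If $M$ is solvable over $E$, then $L^S(s,H^{2p}[\psi]/M)$ is meromorphic on $\C$, and
\[
\dim \ZZ^p(X_M)[\psi]=-{\rm ord}_{s=p+1}L^S(s,H^{2p}[\psi]/M).
\]
\item[(ii)] There is a set of primes $\mathcal L(\psi)$ of positive density such that, for $\ell\in\mathcal L(\psi)$ and every finite extension $M$ of $E$, the $\ell$-adic Tate classes over $M$ in $H^{2p}[\psi]$ are spanned by algebraic cycles. If $\psi$ has a Tate summand, this holds for every $\ell$.
\item[(iii)] All algebraic classes in $H^{2p}[\psi]$ are defined over an abelian extension of $E$ and lie in $\DD^p(X)$.
\end{enumerate}
\end{thmA}

Exceptional parameters carry no cycles in small dimension or small codimension. This gives a statement about the whole cohomology.

\begin{cor}
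Suppose that $\min(p,n-p)\leq (n+1)/3$. Then the Tate classes in $H^{2p}(X)$ are algebraic, for all $\ell$ and all $M$. If $M$ is solvable over $E$, their dimension is the order of the pole of $L^S(s,H^{2p}/M)$ at $s=p+1$. In particular this holds in every codimension when $n=5$.
\end{cor}

The CM forms are the source of the exotic classes in [Ra, Remark 9.18]. For ball quotients we can control the analogous part completely. Let $H^n_{\rm CM}(X)$ be the sum of the $H^n[\psi]$ for which $\psi$ is a sum of $N$ characters.

\begin{thmB}
After pull-back to a suitable cover $X_{K'}$, the space $H^n_{\rm CM}(X)$ lies in the algebra generated by $H^1(X_{K'})$, and so comes from abelian varieties of CM type. Consequently, by the Hodge conjecture for such abelian varieties {\rm [OAI]}, every Hodge class in a tensor product $H^{n_1}_{\rm CM}(X_1)\otimes\dots\otimes H^{n_t}_{\rm CM}(X_t)$ is algebraic on $X_1\times\dots\times X_t$.
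\end{thmB}

Some restriction on $\psi$ is needed in Theorem A(iii) if Tate's conjecture is true. This is already visible in dimension four.

\begin{thmC}
Let $n=4$. There are a level $K$ and a cyclic extension $M$ of $E$ such that the order of the pole of $L^S(s,H^4/M)$ at $s=3$ is strictly larger than the dimension of $\DD^2(X)\cap\ZZ^2(X_M)$.
\end{thmC}

We do not know how to construct the missing cycles in Theorem C, and we do not prove Tate's conjecture for the exceptional parameters. The exotic classes on Hilbert modular fourfolds found in [Ra] also remain open.

\medskip

As in [Ra], the $L$-function whose pole produces the cycles is not the $L$-function of the variety. It is the standard $L$-function of $G$, twisted by $\chi^{-1}$. Both have the factor $\zeta_E$, but in the standard $L$-function the pole of this factor can be cancelled by a central zero of another one. This accounts for the definition of an exceptional parameter, and for Theorem C.

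The \emph{first difficulty} is to locate the Tate classes. In the range of [BMM] every class of type $(p,p)$ is algebraic, so this question does not arise. In the middle degree, classes of type $(p,p)$ also occur inside motives of large rank. We need to know the Galois action for all parameters, including the endoscopic and the non-tempered ones. A precise description is announced in [KSZ]. In section 2 we deduce the coarse form that we need from the trace formulas of Kisin, Shin and Zhu [KSZ] and of Labesse [Lab]. The general endoscopic classification is not used.

The \emph{second difficulty} is to pass from a pole to cycles. We show that a harmonic form which is orthogonal to all products of certain theta one-forms is orthogonal to all theta functions, and this contradicts the pole. The use of theta lifts, and of products of classes of type $(1,1)$, follows [BMM], which builds on Kudla and Millson [KM]. What allows us to reach the middle degree is that the Galois action, rather than a bound on the degree, singles out a character in $\psi$. The cycles come in the end from Faltings' theorem, applied to Albanese varieties.

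The preprint [OAI] is used only for the last assertion of Theorem B.

\section{The three ranks}

Fix $\overline\Q\subset\C$, and embed $E$ in $\overline\Q$ by the embedding $\tau$ above $v_1$ which identifies it with the reflex field. Put $H^i=H^i(X(\C),\C)$. Given $\ell$ and an isomorphism $\iota:\overline\Q_\ell\to\C$, we identify $H^i$ with $H^i_{et}(X_{\overline\Q},\overline\Q_\ell)$. Spaces of cycle classes are taken with coefficients in $\C$.

Let $S$ be a finite set of places of $F$ containing the archimedean ones. We assume that $S$ is the full inverse image of a set of places of $\Q$, that $E/\Q$ is unramified outside $S$, and that $K$ is hyperspecial outside $S$. We enlarge $S$ when necessary. The spherical Hecke algebra $\T$ outside $S$ acts semisimply on $H^i$, by correspondences defined over $E$. For a character $\psi$ of $\T$, put
\begin{equation}
\begin{aligned}
r^p_{\rm alg}(\psi,M)&=\dim\ZZ^p(X_M)[\psi],\\
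r^p_{\ell}(\psi,M)&=\dim \big(H^{2p}[\psi](p)\big)^{{\rm Gal}(\overline\Q/M)},\\
r^p_{\rm an}(\psi,M)&=-{\rm ord}_{s=p+1}L^S(s,H^{2p}[\psi]/M).
\end{aligned}
\end{equation}
The first of these does not depend on $\ell$ or $\iota$, and $r^p_{\rm alg}\leq r^p_\ell$.

We also use the limit $H^*(X_\infty)$ of the $H^*(X_{K'})$. With the $L^2$ inner product of harmonic forms, it is an admissible unitary representation of $G(\A_{F,f})$, whose $K$-invariants are $H^*$. Averaging over $K$ is a multiple of push-forward to $X$. The canonical class $\omega_X$ is ample and invariant under $G(\A_{F,f})$, and primitive classes are defined with respect to it.

\section{Decomposition according to Hecke}

For each real place $v$ of $F$ we identify $E_v$ with $\C$. Let $\eta$ be the quadratic character of $E/F$. Let $\Pi$ be a unitary, conjugate self-dual, cuspidal representation of $\GL(m,\A_E)$ whose parameter at each such $v$ is a sum of characters $(z/|z|)^{2c}$, with $c\in\frac12\Z$. We call these numbers $c$ the \emph{exponents} of $\Pi$ at $v$.

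For a character $\chi$ we write $c_v(\chi)$ for its exponent. Its restriction to $\A_F^\times$ is $\eta^{2c_v(\chi)}$, and it has finite order if and only if all its exponents vanish. Conjugate self-dual characters exist with any prescribed exponents that are congruent to one another modulo $\Z$.

Write
\[
\Pi[k]=\Pi|\cdot|^{(k-1)/2}\boxplus\Pi|\cdot|^{(k-3)/2}\boxplus\dots\boxplus\Pi|\cdot|^{(1-k)/2}.
\]
Each exponent $c$ of $\Pi$ gives a \emph{string} $c+\frac{k-1}2,\dots,c-\frac{k-1}2$. A \emph{parameter} is a sum $\psi=\boxplus_j\Pi_j[k_j]$, unramified outside $S$, whose strings at each real place form a partition of
\begin{equation}\label{string}
\{\,n/2,\ n/2-1,\ \dots,\ -n/2\,\}.
\end{equation}
Through unramified base change, $\psi$ defines a character of $\T$, which determines it. At most one $\Pi_j$ has the exponent $0$ at $v_1$. If there is one, we call $\Pi_j[k_j]$ the \emph{central summand}. A Tate summand is central.

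Put $I_j=\{n-k_j+1,\,n-k_j+3,\dots,n+k_j-1\}$. For $i\in I_j$, the representation $\Pi_j|\cdot|^{(m_j-1-i)/2}$ is regular algebraic and polarizable. By [BLGGT, Theorem 2.1.1] and [Ca], there is a semisimple representation $\rho_{j,i}$ of ${\rm Gal}(\overline\Q/E)$, pure of weight $i$, with
\begin{equation}\label{Lrho}
L^S(s,\rho_{j,i})=L^S(s-i/2,\Pi_j).
\end{equation}
Its Hodge--Tate weights at an embedding are the numbers $i/2-c$, where $c$ runs through the corresponding exponents of $\Pi_j$. Moreover $\Pi_j$ is tempered at every finite place.

Depending on the sign conventions for the Shimura datum and for reciprocity, $\Pi_j$ should be replaced by its contragredient in the definition of $\rho_{j,i}$. This choice is the same for all $\psi$, and none of our arguments depends on it.

\begin{prop}\label{galois}
Every character of $\T$ occurring in $H^*$ comes from a parameter $\psi$. There are integers $e_j\geq0$ such that, for all $i$,
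\[
H^i[\psi]^{ss}\simeq\bigoplus_{j:\ i\in I_j}\rho_{j,i}^{\oplus e_j}.
\]
The dimension of $H^{p,p}[\psi]$ is $e_j$ if $\Pi_j[k_j]$ is central and $|2p-n|\leq k_j-1$. It is zero if there is no such $j$.
\end{prop}

\begin{proof}
Let $\mathfrak q$ be a prime of $E$ of degree one over a rational prime $q\neq\ell$ outside $S$. Let $f\in\T$ be supported away from $q$. By [KSZ, Theorem 1], for all large $\nu$,
\begin{equation}\label{ksz}
\sum_i(-1)^i\tr(f\times{\rm Fr}_{\mathfrak q}^\nu\mid H^i)=\sum_{G'}\iota(G,G')\,ST^{G'}_{\rm ell}(f^{G'}).
\end{equation}
Here $G'$ runs over the elliptic endoscopic groups, which are the quasi-split groups $\U(N_1)\times\U(N_2)$ with $N_1+N_2=N$. No central extensions are needed, because the derived group of $G$ is simply connected and its center is compact at infinity.

The function $f^{G'}$ is the one constructed in [Ko, \S7].
\begin{itemize}
\item At the finite places of $S$ it is a fixed transfer of the unit element of level $K$.
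\item At infinity it is a fixed combination of stable Euler--Poincar\'e functions, whose infinitesimal characters transfer to (\ref{string}).
\item Away from $S$ and $q$ it is the spherical transfer of $f$.
\item At $q$ it is spherical, and its trace on an unramified representation is $q^{\nu n/2}(\tr A_1^\nu-\tr A_2^\nu)$. Here $A_1\oplus A_2\in\GL(N,\C)$ is the transferred Satake parameter at $\mathfrak q$.
\end{itemize}

Since $F\neq\Q$, the simple twisted trace formula applies ([Lab, Th\'eor\`eme 4.12]; see also [Sh, \S4]). It identifies $ST^{G'}_{\rm ell}(f^{G'})$ with the discrete part of the twisted trace formula for $\GL(N_1)\times\GL(N_2)$ over $E$, evaluated at an associated function. No condition is imposed at the finite places. This discrete part is a finite linear combination of twisted traces of isobaric sums of discrete representations.

The infinitesimal character is regular, so each of these discrete representations is conjugate self-dual. By [MW] it has the form $\Pi[k]$. After twisting by the characters which define the $L$-embedding of $G'$, each term is therefore a parameter $\psi$ together with a partition of its summands into two sets. The twisted traces at the places of $S$ do not depend on $f$, $\mathfrak q$ or $\nu$. So the right side of (\ref{ksz}) has the form
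\[
\sum_\psi\psi(f)\sum_j\gamma_{\psi,j}\sum_{i\in I_j}\tr({\rm Fr}_{\mathfrak q}^\nu\mid\rho_{j,i}),
\]
with constants $\gamma_{\psi,j}\in\C$ independent of $f$, $\mathfrak q$ and $\nu$.

Only finitely many characters of $\T$ occur on either side. For almost all $q$ they remain distinct away from $q$, so $f$ can be chosen to isolate any one of them. Both sides are then finite sums of exponentials in $\nu$, so they agree for all $\nu$. If the isolated character does not come from a parameter, the alternating trace vanishes, and by purity the character does not occur in $H^*$. Otherwise, Chebotarev's theorem and purity give
\[
(-1)^i\,[H^i[\psi]]=\sum_{j:\ i\in I_j}\gamma_{\psi,j}[\rho_{j,i}]
\]
in the complexified Grothendieck group. For fixed $i$ the Hodge--Tate weights of $\bigoplus_j\rho_{j,i}$ at any one embedding are distinct, so this sum is multiplicity free. Hence $e_j=(-1)^i\gamma_{\psi,j}$ is a non-negative integer. It does not depend on $i\in I_j$, since all elements of $I_j$ have the same parity.

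The Hodge--Tate decomposition [F2] commutes with correspondences. So $\dim H^{p,p}[\psi]$ is the multiplicity of the weight $p$ in $H^{2p}[\psi]$ at the embedding $\iota^{-1}\tau$. That weight corresponds to the exponent $0$ at $v_1$, which gives the last assertion.
\end{proof}

In particular, a tempered parameter contributes only to $H^n$.

Suppose next that $H^1[\psi]\neq0$. Then $\psi$ has a summand of length $n$. Since $2n>N$, we have $\psi=\mu[n]\boxplus\mu'$ for two characters $\mu$ and $\mu'$. The Galois action on $H^1$ is semisimple [F1], so we obtain the following.

\begin{lem}\label{H1}
The Galois group acts on $H^1[\mu[n]\boxplus\mu']$ through the character attached to $\mu|\cdot|^{-1/2}$.
\end{lem}

\section{Tate classes and the inequality $r_{\rm alg}\leq r_{\rm an}$}

Suppose that $\psi$ has a Tate summand $\chi[k]$. Then $k=N-2r$ for an integer $r\geq0$. Let $e$ be the multiplicity of this summand in Proposition \ref{galois}. Put
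\[
t^p(\psi,M)=e\qquad\text{if }\ r\leq p\leq n-r\ \text{ and }\ \chi\circ N_{M/E}=1.
\]
In all other cases, including the case where $\psi$ has no Tate summand, put $t^p(\psi,M)=0$.

Let $\mathcal L(\psi)$ be the set of primes $\ell$ such that, for every $\iota$, the Galois representations attached to the central summand are irreducible. If there is no central summand, let it be the set of all primes. By Patrikis and Taylor [PT, Theorem D], $\mathcal L(\psi)$ contains a set of positive density. It contains every prime if the central summand has $m_j\leq3$ [BlRo, Theorem 2.2.1].

\begin{prop}\label{upper}
Let $\psi$ be any parameter.
\begin{enumerate}
\item[(a)] For $\ell\in\mathcal L(\psi)$ and any $M$, we have $r^p_{\rm alg}(\psi,M)\leq r^p_\ell(\psi,M)\leq t^p(\psi,M)$.
\item[(b)] For $M$ solvable over $E$, the function $L^S(s,H^{2p}[\psi]/M)$ is meromorphic on $\C$, and $r^p_{\rm an}(\psi,M)=t^p(\psi,M)$.
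\end{enumerate}
\end{prop}

\begin{proof}
(a) Suppose that $\rho_{j,2p}(p)$ has a non-zero vector fixed by an open subgroup. Then it has the Hodge--Tate weight $0$ at $\iota^{-1}\tau$. So the summand is central and $\rho_{j,2p}$ is irreducible. The vectors fixed by a small open normal subgroup form a non-zero subrepresentation, hence the whole space. All the Hodge--Tate weights of $\rho_{j,2p}(p)$ therefore vanish. They are distinct at each embedding, so $m_j=1$ and $\Pi_j$ has finite order. By Proposition \ref{galois}, the trivial character of ${\rm Gal}(\overline\Q/M)$ thus occurs exactly $t^p(\psi,M)$ times in the semisimplification of $H^{2p}[\psi](p)$.

(b) By [AC], each $\Pi_j$ has a base change $\Pi_{j,M}$, which is an isobaric sum of unitary cuspidal representations. By (\ref{Lrho}),
\[
L^S(s,H^{2p}[\psi]/M)=\prod_{j:\ 2p\in I_j}L^S(s-p,\Pi_{j,M})^{e_j}.
\]
This is meromorphic. By [JS], the order of the pole of $L^S(s,\Pi_{j,M})$ at $s=1$ is the multiplicity of the trivial character in $\Pi_{j,M}$.

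In a cyclic extension of prime degree, the cuspidal summands of the base change of a cuspidal representation are conjugate to one another. So if one of them has all its exponents zero, the representation below has the same property. Descending the tower, we see that the trivial character can occur in $\Pi_{j,M}$ only if all exponents of $\Pi_j$ vanish. Then $\Pi_j$ is a character of finite order, and the assertion follows.
\end{proof}

\section{Theta one-forms}

Let $W$ be a skew-hermitian space over $E$ of dimension $m$, with $1\leq m\leq n$. Let $\chi$ be a conjugate self-dual character whose restriction to $\A_F^\times$ is $\eta^m$. Fix an additive character. Using $\chi$ to split the metaplectic cover over $G$, and an auxiliary character to split it over $\U(W)$, we get a Weil representation of $G(\A_F)\times\U(W)(\A_F)$ [Ku2] and theta functions $\theta(g,h;\varphi)$. If $W=W'\oplus W''$ and $\chi=\chi'\chi''$, then
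\begin{equation}\label{mult}
\theta(g,1;\varphi'\otimes\varphi'')=\theta(g,1;\varphi')\,\theta(g,1;\varphi'').
\end{equation}

We recall the Fock model ([KV], [Ho], [Ic2]). Let $W$ have signature $(a_v,b_v)$ at the real place $v$. The Fock space is
\[
\mathcal P_v=\C[z_{i\alpha},w_{i\beta}],\qquad 1\leq i\leq N,\quad 1\leq\alpha\leq a_v,\quad 1\leq\beta\leq b_v .
\]
Put $t_v=c_v(\chi)+(a_v-b_v)/2$, which is an integer.

For $v\neq v_1$, the group $\U(N)$ acts by the standard representation on each column of $z$ and by its dual on each column of $w$. This action is twisted by $\det^{t_v}$.

For $v=v_1$, the maximal compact subgroup is $K_1=\U(n)\times\U(1)$. The factor $\U(n)$ acts in the same way on the first $n$ rows, with the twist $\det^{t_v}$. The factor $\U(1)$ acts on $z_{N\alpha}$ and $w_{N\beta}$ with weights $-1$ and $1$, and this action is twisted by the weight $c_v(\chi)-(a_v-b_v)/2$. Write $\pp=\pp^+\oplus\pp^-$ for the complexified tangent space of the ball. Up to non-zero constants, the root vectors $X_i^\pm\in\pp^\pm$, for $1\leq i\leq n$, act by
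\begin{equation}\label{paction}
X_i^+=\sum_\alpha z_{i\alpha}z_{N\alpha}+\sum_\beta\frac{\partial^2}{\partial w_{i\beta}\partial w_{N\beta}},\qquad
X_i^-=\sum_\beta w_{i\beta}w_{N\beta}+\sum_\alpha\frac{\partial^2}{\partial z_{i\alpha}\partial z_{N\alpha}} .
\end{equation}

We say that a form has type $(a,b)$ if it is supported on $\Lambda^a\pp^+\otimes\Lambda^b\pp^-$. For $a+b\leq n$, the primitive part of this space is the irreducible representation $\delta_{a,b}$ of $K_1$ with highest weight
\[
(1^a,0^{n-a-b},(-1)^b;\ b-a).
\]
We extend $\delta_{a,b}$ to $K_\infty=K_1\times\prod_{v\neq v_1}\U(N)$ by letting the other factors act trivially. Put $\mathcal P=\bigotimes_v\mathcal P_v$. Call the pair $(W,\chi)$ \emph{adapted} if $t_v=0$ for every real place $v$.

\begin{lem}\label{sign}
Let $a+b=m$ and $c_{v_1}(\chi)=(b-a)/2$. If $\delta_{a,b}$ occurs in $\mathcal P$, then $(W,\chi)$ is adapted and $W$ has signature $(a,b)$ at $v_1$.
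\end{lem}

\begin{proof}
Before twisting, a highest weight of $\U(N)$ or $\U(n)$ in $\mathcal P_v$ has at most $a_v$ positive entries and at most $b_v$ negative entries. For $v\neq v_1$ the weight $(-t_v,\dots,-t_v)$ must occur. Since $m<N$, this forces $t_v=0$.

For $v=v_1$ we have $t_v=a_v-a=b-b_v$, and the weight $(1^a,0^{n-m},(-1)^b)-(t_v,\dots,t_v)$ must occur. If $t_v>0$, it has at least $n-a\geq b>b_v$ negative entries. If $t_v<0$, it has at least $n-b\geq a>a_v$ positive entries. Both are impossible.
\end{proof}

Let $(W,\mu)$ be an adapted pair with $\dim W=1$, and let $\xi_i^\pm$ be the basis dual to the $X_i^\pm$. According as the signature at $v_1$ is $(1,0)$ or $(0,1)$, put
\[
\varphi_W=\sum_{i\leq n}z_i\,\xi_i^+\qquad\text{or}\qquad\varphi_W=\sum_{i\leq n}w_i\,\xi_i^-,
\]
with the constant polynomial $1$ at the other real places. This is a $K_\infty$-equivariant map $\pp\to\mathcal P$. It is a cocycle by (\ref{paction}); in the first case, for example, $d\varphi_W$ is a multiple of $z_N\sum_{i,j}z_jz_i\,\xi_j^+\wedge\xi_i^+=0$. So for every finite Schwartz function $\varphi_f$, the expression $\theta(g,1;\varphi_W\otimes\varphi_f)$ defines a closed one-form on some $X_{K'}$. We call it a \emph{theta one-form of character $\mu$}. These forms are classical; see [BoW, Chapter VIII].

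Now let $(W,\chi)$ be adapted, of dimension $m$ and of signature $(a,b)$ at $v_1$. Choose an orthogonal decomposition $W=W_1\oplus\dots\oplus W_m$ into lines. Choose characters $\mu_i$ such that each $(W_i,\mu_i)$ is adapted. Then $\chi^{-1}\prod\mu_i$ has finite order, and after modifying $\mu_1$ we may assume that $\prod\mu_i=\chi$.

If $\chi$ has finite order, then $a_v=b_v$ for all $v$. In this case we use weak approximation to choose the lines so that $W_{2i-1}$ and $W_{2i}$ have opposite signs at every real place. Then each $\mu_{2i-1}\mu_{2i}$ has finite order.

Put
\[
\varphi_W=\varphi_{W_1}\wedge\dots\wedge\varphi_{W_m}:\ \Lambda^a\pp^+\otimes\Lambda^b\pp^-\longrightarrow\mathcal P .
\]
Let $A_\chi^{a,b}\subset H^{a,b}(X_\infty)$ be the span of the classes of the forms $\theta(g,1;\varphi_W\otimes\varphi_f)$, as $W$ and $\varphi_f$ vary. This space is stable under $G(\A_{F,f})$. By (\ref{mult}) it is spanned by products of $m$ theta one-forms.

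The next lemma is a case of the generation theorem of [BMM]. We include a proof, following Howe's method [Ho].

\begin{lem}\label{generate}
Let $(W,\chi)$ be adapted, of signature $(a,b)$ at $v_1$. Then the $\delta_{a,b}$-isotypic subspace of $\mathcal P$ is generated by $\varphi_W(\delta_{a,b})$ under the Lie algebra of $\prod_{v\mid\infty}\U(W_v)$.
\end{lem}

\begin{proof}
For $v\neq v_1$, the invariants of $\U(N)$ are the polynomials in the $\sum_iz_{i\alpha}w_{i\beta}$. Multiplication by these elements belongs to the action of the Lie algebra of $\U(W_v)$. So the invariants are generated by $1$.

For $v=v_1$, put $Q_{\alpha\beta}=\sum_{i\leq n}z_{i\alpha}w_{i\beta}$ and $Q'_{\alpha\beta}=z_{N\alpha}w_{N\beta}$. Let $\Delta_{\alpha\beta}$ and $\Delta'_{\alpha\beta}$ be the corresponding Laplacians, and let $\mathcal H$ be their common kernel. Then $\mathcal P_v=\C[Q,Q']\,\mathcal H$. Up to non-zero constants in each term, the Lie algebra of $\U(W_v)$ contains the operators
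\[
Q_{\alpha\beta}+\Delta'_{\alpha\beta}\qquad\text{and}\qquad Q'_{\alpha\beta}+\Delta_{\alpha\beta}.
\]
The Laplacians commute with $K_1$ and lower the degree. By induction on the degree, each isotypic subspace of $\mathcal P_v$ is therefore generated by its intersection with $\mathcal H$.

After removing the twist, $\delta_{a,b}$ has highest weight $(1^a,0^{n-m},(-1)^b;0)$. The only harmonics of weight $0$ in the last row are the constants. By [KV], the multiplicity space of $(1^a,0^{n-m},(-1)^b)$ in the harmonics in the first $n$ rows is the representation $\det\boxtimes\det$ of $\GL(a)\times\GL(b)$, up to duality. So $\delta_{a,b}$ occurs exactly once in $\mathcal H$, with highest weight vector
\[
\det(z_{i\alpha})_{i\leq a}\cdot\det(w_{i\beta})_{n-b<i\leq n}.
\]
Up to sign, this is the value of $\varphi_W$ on $X_1^+\wedge\dots\wedge X_a^+\wedge X^-_{n-b+1}\wedge\dots\wedge X_n^-$, which is the highest weight vector of $\delta_{a,b}$.
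\end{proof}

\begin{lem}\label{divisors}
If $\chi$ has finite order, then $A_\chi^{r,r}$ is contained in the span of the products of $r$ divisor classes on the varieties $X_{K'}$.
\end{lem}

\begin{proof}
Let $u$ be the class of a theta one-form of character $\mu$. We first show that it lies in the sum of the spaces $H^1[\mu[n]\boxplus\mu']$, with $\mu'$ varying.

Let $w$ be a split place of $E$ where all the data are unramified. The local Weil representation is $C_c^\infty(F_w^N)$, twisted by $\mu_w(\det)|\det|^{1/2}$. Its irreducible quotients are subquotients of representations induced from the characters $(\mu_w\circ\det)\boxtimes\lambda$ of $\GL(n)\times\GL(1)$. So every Hecke eigencomponent of $u$ has $\mu_w(\varpi_w)q_w^{(n-1)/2}$ among its Satake parameters at $w$. Such a component has a parameter $\nu[n]\boxplus\nu'$. Comparing absolute values gives $\nu_w=\mu_w$ for almost all split $w$, and hence $\nu=\mu$.

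Now let $u$ and $u'$ have characters $\mu_{2i-1}$ and $\mu_{2i}$. Restrict to a geometric component of $X_{K'}$, and view $u$ and $u'$ as classes on its Albanese variety. The character $\mu_{2i-1}\mu_{2i}$ has finite order. So by Lemma \ref{H1}, an open subgroup of the Galois group acts on $u\cup u'$ by the inverse of the cyclotomic character. By Faltings [F1], $u\cup u'$ is a linear combination of divisor classes. The space $A^{r,r}_\chi$ is spanned by products of $r$ classes of this form.
\end{proof}

\section{From a pole to products of one-forms}

We use the following form of the relation between poles and theta lifts. It descends from the work of Kudla and Rallis. For unitary groups see [Liu, Theorem B.4], and also [Wu] and [Ya].

\begin{thm}\label{pole}
Let $\pi\subset L^2(G(F)\backslash G(\A_F))$ be irreducible. Let $1\leq m\leq n$, and let $\chi$ be a conjugate self-dual character restricting to $\eta^m$. Suppose that $L^S(s,\pi\times\chi^{-1})$ has a pole at $s=(N-m+1)/2$. Then there is a skew-hermitian space $W$ of dimension $m$ such that $\pi$ is not orthogonal to all the functions $\theta(\,\cdot\,,h;\varphi)$ attached to $(W,\chi)$.
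\end{thm}

Here $\pi$ is automatically cuspidal, since $G$ is anisotropic. The statement in [Liu] involves an additional abelian $L$-factor evaluated at $2s$. That factor is finite and non-zero at our point, where $2s\geq2$.

\begin{prop}\label{span}
Let $1\leq m=a+b\leq n$, and let $\chi$ be a conjugate self-dual character with $c_{v_1}(\chi)=(b-a)/2$. Suppose that $L^S(s,\psi\otimes\chi^{-1})$ has a pole at $s=(N-m+1)/2$, and that $H^{a,b}[\psi]$ consists of primitive classes. Then $H^{a,b}[\psi]\subset A_\chi^{a,b}$.
\end{prop}

\begin{proof}
The orthogonal projection of $H^{a,b}(X_\infty)$ onto $H^{a,b}[\psi]$ is given by a Hecke operator, so it preserves $A^{a,b}_\chi$. It therefore suffices to show that a harmonic form $\omega\in H^{a,b}[\psi]$ orthogonal to $A_\chi^{a,b}$ is zero.

Since $\omega$ is primitive, we may regard it as a $K_\infty$-equivariant map from $\delta_{a,b}$ to the smooth functions on $G(F)\backslash G(\A_F)$. Let $f$ be a function in its image. We claim that $f$ is orthogonal to every theta function attached to $(W,\chi)$, for every $W$ of dimension $m$.

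It is enough to consider Schwartz functions $P\otimes\varphi_f$ with $P$ in the $\delta_{a,b}$-isotypic subspace of $\mathcal P$. By Lemma \ref{sign}, we may assume that $(W,\chi)$ is adapted, with signature $(a,b)$ at $v_1$. Put
\[
\Phi(h)=\int_{G(F)\backslash G(\A_F)}\big\langle\theta(g,h;\varphi_W\otimes\varphi_f),\ \omega(g)\big\rangle\,dg,\qquad h\in\U(W)(\A_F).
\]
This function is continuous and left invariant under $\U(W)(F)$.

For $h\in\U(W)(\A_{F,f})$, we may absorb $h$ into $\varphi_f$. Then $\Phi(h)$ is the inner product of the harmonic form $\omega$ with a closed form whose class lies in $A_\chi^{a,b}$. So $\Phi(h)=0$. By real approximation, $\U(W)(F)\,\U(W)(\A_{F,f})$ is dense in $\U(W)(\A_F)$. Hence $\Phi$ vanishes identically.

By Schur orthogonality, $f$ is then orthogonal to $\theta(\,\cdot\,,h;P\otimes\varphi_f)$ for all $h$, all $\varphi_f$ and all $P\in\varphi_W(\delta_{a,b})$. Differentiating in $h$ and applying Lemma \ref{generate}, we get the same for all $P$ in the $\delta_{a,b}$-isotypic subspace. This proves the claim.

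The span of the theta functions is stable under $G(\A_F)$. So the closed subrepresentation generated by $f$ is orthogonal to all of them. If $f\neq0$, this subrepresentation contains an irreducible $\pi$, whose Hecke eigenvalues are those of $\psi$. Then $L^S(s,\pi\times\chi^{-1})=L^S(s,\psi\otimes\chi^{-1})$, which contradicts Theorem \ref{pole}. So $\omega=0$.
\end{proof}

\section{Matching poles with algebraic cycles}

\begin{proof}[Proof of Theorem A]
If $\psi$ has no Tate summand, then $t^p(\psi,M)=0$, and everything follows from Proposition \ref{upper}. So let $\chi[k]$ be the Tate summand, with $k=N-2r$ and multiplicity $e$. By Proposition \ref{galois},
\begin{equation}\label{dims}
\dim H^{p,p}[\psi]=e\ \text{ for }\ r\leq p\leq n-r,\qquad H^{p,p}[\psi]=0\ \text{ otherwise}.
\end{equation}

We first show that $H^{r,r}[\psi]\subset\DD^r(X)$. This is clear if $r=0$. If $r\geq1$, then $H^{r,r}[\psi]$ is primitive by (\ref{dims}). We have
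\[
L^S(s,\psi\otimes\chi^{-1})=\prod_j\ \prod_{u=0}^{k_j-1}L^S\Big(s-\frac{k_j-1}2+u,\ \Pi_j\otimes\chi^{-1}\Big).
\]
At $s=(k+1)/2$, the Tate summand contributes $\zeta_E^S$ at the points $1,2,\dots,k$, which gives a simple pole. For any other summand, the smallest argument is $1+(k-k_j)/2$.

If $k_j\leq k$, all the arguments are at least $1$, and no factor vanishes [JS]. Since $\psi$ is not exceptional, the only other possibility is $k_j=k+1$ with $L(\frac12,\Pi_j\otimes\chi^{-1})\neq0$. The local factors are finite at $\frac12$ because $\Pi_j$ is tempered, so the partial $L$-function does not vanish there either. The remaining arguments for this summand exceed $1$.

Hence $L^S(s,\psi\otimes\chi^{-1})$ has a pole at $(k+1)/2=(N-2r+1)/2$. Proposition \ref{span} gives $H^{r,r}[\psi]\subset A_\chi^{r,r}$. Applying Lemma \ref{divisors} and averaging over $K$, we get $H^{r,r}[\psi]\subset\DD^r(X)$.

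By the hard Lefschetz theorem and (\ref{dims}), we have $H^{p,p}[\psi]=\omega_X^{p-r}\cup H^{r,r}[\psi]$ for $r\leq p\leq n-r$. Therefore
\[
\ZZ^p(X_{\overline\Q})[\psi]=H^{p,p}[\psi]\subset\DD^p(X)\qquad\text{for all }p .
\]
The Galois group acts on $\ZZ^p(X_{\overline\Q})[\psi]$ through a finite quotient, hence semisimply. Its constituents have Hodge--Tate weight $0$, so by Proposition \ref{galois} they come from the central summand. The action is thus by the finite order character attached to $\chi$. This proves (iii), and it shows that
\[
r^p_{\rm alg}(\psi,M)=t^p(\psi,M)\qquad\text{for every }M.
\]
Parts (i) and (ii) now follow from Proposition \ref{upper}.
\end{proof}

\begin{proof}[Proof of the Corollary]
Put $p'=\min(p,n-p)$, so that $3p'\leq N$. We compare the three ranks for each $\psi$.

If no central summand contributes to $H^{2p}[\psi]$, then $H^{p,p}[\psi]=0$. In this case there are no Tate classes for any $\ell$, by the Hodge--Tate decomposition, and $t^p(\psi,M)=0$. So all three ranks vanish.

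Otherwise the central summand $\Pi_j[k]$ has $k\geq N-2p'\geq N/3$. So $m_j\leq3$, and $\mathcal L(\psi)$ contains every prime. If this summand is not a Tate summand, Theorem A applies. If it is one, write $k=N-2r$; then $r\leq p'$. Its string occupies the middle $k$ positions of (\ref{string}), and every other string lies in the $r$ positions on one side. So every other summand has length at most $r\leq p'\leq k$. Thus $\psi$ is not exceptional, and Theorem A applies again.
\end{proof}

\section{Hodge classes in the CM part}

\begin{proof}[Proof of Theorem B]
Let $\psi=\chi_1\boxplus\dots\boxplus\chi_N$. By Proposition \ref{galois}, $H^*[\psi]$ lies in degree $n$, so it is primitive. Let $a+b=n$. By (\ref{string}), exactly one $\chi_j$ has the exponent $(b-a)/2$ at $v_1$. The function
\[
L^S(s,\psi\otimes\chi_j^{-1})=\zeta_E^S(s)\prod_{i\neq j}L^S(s,\chi_i\chi_j^{-1})
\]
has a pole at $s=1$. By Proposition \ref{span}, $H^{a,b}[\psi]$ is spanned by products of $n$ one-forms. Since $H^n_{\rm CM}(X)$ has finite dimension, all the one-forms needed are defined at a single level $K'$.

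By Lemma \ref{H1}, the Galois representation $H^1(X_{K'})$ is a sum of characters. By [F1], the Albanese variety of each geometric component is therefore of CM type. (This is known; see [Liu].)

Now let $\alpha$ be a rational Hodge class on $X_1\times\dots\times X_t$ lying in the given tensor product. Pull it back to a product of suitable covers, and restrict to a connected component $Y$. The resulting class lies in the image of $H^*(A,\C)$, where $A$ is the Albanese variety of $Y$, which is of CM type. Being rational, it lies in the image of $H^*(A,\Q)$. Polarizable Hodge structures are semisimple, so it is the image of a Hodge class on $A$. The main theorem of [OAI] states that every Hodge class on a complex abelian variety of CM type is algebraic. So the pull-back of $\alpha$ is algebraic, and pushing forward shows that $\alpha$ is algebraic.
\end{proof}

\section{A pole not accounted for by divisors}

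In this section $n=4$. We prove Theorem C by constructing an exceptional parameter whose central $L$-value vanishes.

\medskip\noindent{\bf The characters.}
Choose conjugate self-dual characters $\chi'$, $\chi$, $\mu_1$, $\mu_2$ with exponents $\frac32$, $0$, $-1$, $-2$ at every real place. The last three correspond to automorphic characters of $\U(1)$. Their components at the non-split finite places can be prescribed freely, provided almost all are trivial. Indeed $\U(1)(F_v)$ is compact at these places, and the condition imposed by the roots of unity of $E$ can be met by allowing ramification at one split place.

The root number of $\chi'\chi^{-1}$ is $\pm1$, and it is a product of local signs over the non-split places. At an inert place the local sign changes with the parity of the conductor exponent [GGP, \S3]. So we can choose $\chi$ to make the root number $-1$. Then
\begin{equation}\label{zero}
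L(\tfrac12,\chi'\chi^{-1})=0 .
\end{equation}
We also arrange that $\chi$, $\mu_1$ and $\mu_2$ have distinct components at some inert place $v'$. Put
\[
\psi=\chi'[2]\boxplus\chi\boxplus\mu_1\boxplus\mu_2 .
\]

\begin{lem}\label{exist}
There is an irreducible automorphic representation $\pi$ of $G(\A_F)$ with the Hecke eigenvalues of $\psi$ and the following properties.
\begin{enumerate}
\item[(a)] $\pi_{v_1}$ is the discrete series representation with cohomology of type $(2,2)$, and $\pi_v$ is trivial at the other real places.
\item[(b)] At each finite place, the exponents in the cuspidal support of $\pi_v$ have absolute value at most $\frac12$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W_3$ be a skew-hermitian space of dimension $3$, of signature $(1,2)$ at $v_1$ and $(0,3)$ at the other real places. Consider Rogawski's tempered packet on $\U(W_3)$ with base change $\chi\boxplus\mu_1\boxplus\mu_2$. Its local packet at $v'$ has four members, which realize all the characters of the component group. So by the multiplicity formula [Ro, \S14.6], the packet contains an automorphic $\sigma$ such that $\sigma_{v_1}$ is the discrete series with Harish-Chandra parameter $(0;-1,-2)$. Each finite component of $\sigma$ is either supercuspidal or a constituent of a unitary principal series.

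We lift $\sigma$ to $G$, using $\chi'$ for both splittings, in the normalization of [Ic2].

At a real place $v\neq v_1$, the character $\sigma_v=\det^{-1}$ is realized on the constant polynomial, and it lifts to the trivial representation. At $v_1$, the lowest $K$-type $(1;-2,-2)$ of $\sigma_{v_1}$ corresponds in the joint harmonics to $(1,1,-1,-1;0)=\delta_{2,2}$. By Li's theorem ([Li]; see also [Ic2]), the local matrix coefficient integral is non-zero, and the lift is the discrete series with parameter $(2,1,-1,-2;0)$. This is the representation in (a).

At a split place the local lift is non-zero [Mi]. At a non-split finite place, the first occurrences of $\sigma_v$ in the two odd Witt towers add up to $8$ [SZ]. So $\sigma_v$ lifts to at least one of the two hermitian spaces of dimension $5$. It lifts to both unless it comes from a space of dimension $1$. A representation which comes from dimension $1$ is either supercuspidal or has an exponent $\pm\frac12$ in its cuspidal support ([Ku1], [MVW]). So at an inert place $v_0$ where $\sigma$ is unramified, both lifts are non-zero.

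Scaling $W_3$ by an element of $F^\times$ does not change its unitary group. Locally, scaling by a non-norm has the effect of exchanging the two towers. We can choose a totally positive scalar with prescribed norm classes at all the non-split finite places other than $v_0$, almost all of them trivial. In this way we make every local lift to $V$ non-zero.

Since $V$ is anisotropic, the Siegel--Weil formula [Ic1] applies, and it gives the Rallis inner product formula for the global lift. The unramified part of that formula is a non-zero multiple of $L^S(\frac32,\sigma\times\chi'^{-1})$, which is an absolutely convergent Euler product. At the finite places of $S$, the local integrals converge because $\sigma_v$ is tempered. They are non-zero for suitable data because the local lifts are non-zero [GQT, Proposition 11.6]. So the global lift is non-zero. Let $\pi$ be an irreducible constituent of it. Its local components are the local lifts of $\sigma$, and its Hecke eigenvalues are those of $\psi$.

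It remains to prove (b). The cuspidal support of $\sigma_v$ is unitary. By Kudla's description of cuspidal supports under the theta correspondence ([Ku1], [MVW]), and by [Mi] at split places, lifting from dimension $3$ to dimension $5$ can add only the characters $\chi'_v|\cdot|^{\pm1/2}$.
\end{proof}

\begin{lem}\label{nolift}
Let $\xi$ be a conjugate self-dual character with $c_{v_1}(\xi)=0$, and let $W$ have dimension $4$. Then $\pi$ is orthogonal to all the theta functions attached to $(W,\xi)$.
\end{lem}

\begin{proof}
Suppose not. By Yamana [Ya, Theorems 9.1 and 10.1], the complete standard $L$-function $L(s,\pi\times\xi^{-1})$ then has a pole at $(6-m_0)/2\geq1$, where $m_0\leq4$ is the dimension of first occurrence.

The local factors of this $L$-function are computed from the Langlands classification, and those of tempered representations are holomorphic for $\Re(s)>0$ [Ya]. By Lemma \ref{exist}, all the local factors are therefore holomorphic for $\Re(s)>\frac12$. The partial $L$-function is
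\[
L^S(s+\tfrac12,\chi'\xi^{-1})\,L^S(s-\tfrac12,\chi'\xi^{-1})\,L^S(s,\chi\xi^{-1})\,L^S(s,\mu_1\xi^{-1})\,L^S(s,\mu_2\xi^{-1}).
\]
The characters $\chi'\xi^{-1}$ and $\mu_i\xi^{-1}$ have non-zero exponent at $v_1$, so their $L$-functions are entire. The only possible pole in $\Re(s)\geq1$ is thus a simple pole at $s=1$, when $\xi=\chi$. It is cancelled by (\ref{zero}). This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem C]
Choose $K$ with $\pi_f^K\neq0$. By Lemma \ref{exist}, $\pi$ gives a non-zero harmonic form $\omega\in H^{2,2}[\psi]$. It is primitive, because $H^2[\psi]=0$. We claim that $\omega$ is orthogonal to the product of any two classes in $H^{1,1}(X_\infty)$.

Let $\psi'$ be a parameter which contributes to $H^{1,1}$ at some level. By Proposition \ref{galois}, its central summand has length $5$ or $3$, so it is given by a character $\xi$ with $c_{v_1}(\xi)=0$. If the length is $5$, then $H^{1,1}[\psi']=\omega_X\cup H^0[\psi']$. If it is $3$, then $H^{1,1}[\psi']$ is primitive, and all the other summands have length $1$. Then $L^S(s,\psi'\otimes\xi^{-1})$ has a pole at $s=2$, and Proposition \ref{span} gives $H^{1,1}[\psi']\subset A_\xi^{1,1}$.

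Multiples of $\omega_X$ are orthogonal to the primitive class $\omega$. By (\ref{mult}), the product of a class in $A^{1,1}_{\xi_1}$ and a class in $A^{1,1}_{\xi_2}$ is represented by a form whose coefficients are theta functions, for spaces of dimension $4$ and the character $\xi_1\xi_2$. Such a product is orthogonal to $\omega$ by Lemma \ref{nolift}. This proves the claim.

It follows that $\omega$ is orthogonal to $\DD^2(X)$. Let $M$ be the cyclic extension of $E$ cut out by $\chi$. By Propositions \ref{galois} and \ref{upper},
\[
\dim\DD^2(X)[\psi]<\dim H^{2,2}[\psi]=r^2_{\rm an}(\psi,M).
\]
For every other parameter $\psi'$, Proposition \ref{upper} gives $r^2_{\rm alg}(\psi',M)\leq r^2_{\rm an}(\psi',M)$. Summing over all parameters proves the theorem.
\end{proof}

\addcontentsline{toc}{section}{Bibliography}
\section*{Bibliography}

\begin{description}
\item[{[AC]}] J.~Arthur and L.~Clozel, {\it Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Studies {\bf 120} (1989).
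\item[{[BLGGT]}] T.~Barnet-Lamb, T.~Gee, D.~Geraghty and R.~Taylor, Potential automorphy and change of weight, Ann. of Math. {\bf 179} (2014).
\item[{[BMM]}] N.~Bergeron, J.~Millson and C.~Moeglin, The Hodge conjecture and arithmetic quotients of complex balls, Acta Math. {\bf 216} (2016).
\item[{[BlRo]}] D.~Blasius and J.~Rogawski, Tate classes and arithmetic quotients of the two-ball, in {\it The zeta functions of Picard modular surfaces}, CRM, Montr\'eal (1992).
\item[{[BoW]}] A.~Borel and N.~Wallach, {\it Continuous cohomology, discrete subgroups, and representations of reductive groups}, second edition, AMS (2000).
\item[{[Ca]}] A.~Caraiani, Local-global compatibility and the action of monodromy on nearby cycles, Duke Math. J. {\bf 161} (2012).
\item[{[F1]}] G.~Faltings, Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern, Invent. Math. {\bf 73} (1983).
\item[{[F2]}] G.~Faltings, $p$-adic Hodge theory, J. Amer. Math. Soc. {\bf 1} (1988).
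\item[{[GGP]}] W.T.~Gan, B.~Gross and D.~Prasad, Restrictions of representations of classical groups: examples, Ast\'erisque {\bf 346} (2012).
\item[{[GQT]}] W.T.~Gan, Y.~Qiu and S.~Takeda, The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula, Invent. Math. {\bf 198} (2014).
\item[{[HLR]}] G.~Harder, R.P.~Langlands and M.~Rapoport, Algebraische Zyklen auf Hilbert-Blumenthal-Fl\"achen, J. Reine Angew. Math. {\bf 366} (1986).
\item[{[Ho]}] R.~Howe, Transcending classical invariant theory, J. Amer. Math. Soc. {\bf 2} (1989).
\item[{[Ic1]}] A.~Ichino, On the Siegel--Weil formula for unitary groups, Math. Z. {\bf 255} (2007).
\item[{[Ic2]}] A.~Ichino, Theta lifting for discrete series representations of real unitary groups, arXiv:2002.09148.
\item[{[JS]}] H.~Jacquet and J.~Shalika, A non-vanishing theorem for zeta functions of $\GL_n$, Invent. Math. {\bf 38} (1976).
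\item[{[KV]}] M.~Kashiwara and M.~Vergne, On the Segal--Shale--Weil representations and harmonic polynomials, Invent. Math. {\bf 44} (1978).
\item[{[KSZ]}] M.~Kisin, S.W.~Shin and Y.~Zhu, {\it The stable trace formula for Shimura varieties of abelian type}, arXiv:2110.05381, version of November 2026.
\item[{[Ko]}] R.~Kottwitz, Shimura varieties and $\lambda$-adic representations, in {\it Automorphic forms, Shimura varieties, and $L$-functions I}, Academic Press (1990).
\item[{[Ku1]}] S.~Kudla, On the local theta-correspondence, Invent. Math. {\bf 83} (1986).
\item[{[Ku2]}] S.~Kudla, Splitting metaplectic covers of dual reductive pairs, Israel J. Math. {\bf 87} (1994).
\item[{[KM]}] S.~Kudla and J.~Millson, Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables, Publ. Math. IH\'ES {\bf 71} (1990).
\item[{[Lab]}] J.-P.~Labesse, Changement de base CM et s\'eries discr\`etes, in {\it On the stabilization of the trace formula}, International Press (2011).
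\item[{[Li]}] J.-S.~Li, Theta lifting for unitary representations with non-zero cohomology, Duke Math. J. {\bf 61} (1990).
\item[{[Liu]}] Y.~Liu, Fourier--Jacobi cycles and arithmetic relative trace formula, Camb. J. Math. {\bf 9} (2021).
\item[{[Mi]}] A.~M\'inguez, Correspondance de Howe explicite: paires duales de type II, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 41} (2008).
\item[{[MVW]}] C.~Moeglin, M.-F.~Vign\'eras and J.-L.~Waldspurger, {\it Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. {\bf 1291} (1987).
\item[{[MW]}] C.~Moeglin and J.-L.~Waldspurger, Le spectre r\'esiduel de $\GL(n)$, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 22} (1989).
\item[{[OAI]}] OpenAI, The rational Hodge conjecture for CM abelian varieties, preprint (September 2026), github.com/openai/math.
\item[{[PT]}] S.~Patrikis and R.~Taylor, Automorphy and irreducibility of some $l$-adic representations, Compositio Math. {\bf 151} (2015).
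\item[{[Ra]}] D.~Ramakrishnan, Algebraic cycles on Hilbert modular fourfolds and poles of $L$-functions, arXiv:math/0310162.
\item[{[Ro]}] J.~Rogawski, {\it Automorphic representations of unitary groups in three variables}, Ann. of Math. Studies {\bf 123} (1990).
\item[{[Sh]}] S.W.~Shin, Galois representations arising from some compact Shimura varieties, Ann. of Math. {\bf 173} (2011).
\item[{[SZ]}] B.~Sun and C.-B.~Zhu, Conservation relations for local theta correspondence, J. Amer. Math. Soc. {\bf 28} (2015).
\item[{[Wu]}] C.~Wu, Poles of Eisenstein series and theta lifts for unitary groups, arXiv:2104.11954.
\item[{[Ya]}] S.~Yamana, $L$-functions and theta correspondences, Invent. Math. {\bf 196} (2014).
\end{description}

\end{document}
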